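\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tp}{\mathsf{T}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Modular Duality and General Solutions\\ of the $q$-Painlev\'e Equations on the Unit Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

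\begin{document}
\maketitle

\begin{abstract}
We construct a Riemann--Hilbert correspondence for linear $q$-difference systems which holds for every $q\in\C^\times$. It covers $|q|=1$ with no Diophantine condition. If $q=e^{2\pi ib^2}$, the monodromy of a rational system of any rank, regular or irregular, is a rational $\tilde q$-difference system with $\tilde q=e^{2\pi i/b^2}$, and the correspondence is an involution. We use it to solve the $q$-Painlev\'e VI, V, $\mathrm{III}_1$, $\mathrm{III}_2$ and $\mathrm{III}_3$ equations for all $q$. Each equation has two independent first integrals, and they are the dependent variables of the same equation with $\tilde q$ in place of $q$. The general solution is meromorphic in $\log t$, in the integration constants, and in $b$ across the unit circle. We also show that every initial value in $(\C^\times)^2$ is attained by a solution meromorphic in $\log t$.
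\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 39A13; 39A45; 33E17; 34M50

\section{Introduction}

The $q$-Painlev\'e equations are the multiplicative members of Sakai's list \cite{S} of discrete Painlev\'e equations. Their solutions are nonlinear special functions, and the basic problem is to describe the general one.

Two descriptions are available. The first is by series. Tau functions were written as Fourier series of $q$-Nekrasov functions in \cite{BS} for $q$-$\mathrm{P_{III_3}}$, in \cite{JNS} for $q$-$\mathrm{P_{VI}}$, and in \cite{MN} for $q$-$\mathrm{P_V}$ and the $q$-$\mathrm{P_{III}}$ equations; see also \cite{Ga,Sh}. The second is by monodromy. Birkhoff \cite{Bi} attached a connection matrix to a linear $q$-difference system, and this grew into a Riemann--Hilbert correspondence \cite{RSZ,Sa}. The equation $q$-$\mathrm{P_{VI}}$ preserves the connection matrix \cite{JS}. The resulting first integrals and tau function are studied in \cite{DR,JR,ORS}.

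Both descriptions are made for $|q|\ne1$. On the unit circle the Nekrasov series and the local solutions of the linear system acquire small divisors, and the elliptic curve $\C^\times/q^\Z$ carrying the connection matrix ceases to exist. Yet $|q|=1$ is the case of a real Planck constant in the theory of quantum curves, where a one-parameter family of solutions was proposed in \cite{BGT}. Linear systems with $|q|=1$ have been classified locally under Diophantine conditions \cite{DV}. As far as we know, neither a global correspondence nor a general solution of the $q$-Painlev\'e equations has been obtained on the unit circle. The existence of a meromorphic solution of $q$-$\mathrm{P_{VI}}$ with a prescribed value is noted as unknown in \cite{DH}.

In this paper we give both, for all $q$. Write $q=e^{2\pi ib^2}$ with $\Re b>0$, so that the unit circle corresponds to real $b$. We show that every invertible rational matrix $A$ has a fundamental solution $\Psi$ of exponential growth in horizontal strips, and that
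\begin{gather}\label{bi}
\Psi(x+ib)=A\big(e^{2\pi bx}\big)\Psi(x),\qquad \Psi(x+i/b)=\Psi(x)\tilde A\big(e^{2\pi x/b}\big)^{\tp}
\end{gather}
with a second rational matrix $\tilde A$. The map $A\mapsto\tilde A$ is an anti-equivalence between $q$-difference and $\tilde q$-difference systems (Theorem~\ref{thmA}). It refines to a duality of vector bundles with connections, which preserves local data and holomorphic families (Theorem~\ref{thmB}). For the $q$-Painlev\'e equations it gives a meromorphic map $\cR_b(\theta)$, where $t=e^{2\pi b\theta}$, such that
\begin{gather*}
\cR_b(\theta+ib)\circ T_\theta=\cR_b(\theta),\qquad \cR_b(\theta+i/b)=\tilde T_\theta\circ\cR_b(\theta),\qquad \cR_b(\theta)^{-1}=\cR_{1/b}(\theta).
\end{gather*}
Here $T_\theta$ is the time step of the equation and $\tilde T_\theta$ is that of the dual equation. Thus $\cR_b$ is a complete set of first integrals and $\cR_{1/b}$ is the general solution (Theorem~\ref{thmC}). The solutions are constructed from the linear problem; we do not express them as sums over partitions.

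We treat six equations, all of the form
\begin{gather}\label{qP}
z\overline z=\frac{P(y)}{qQ(y)},\qquad
y\overline y=\frac{q\big(Q(0)\overline z^2-(\rho_1+\rho_2)t\overline z+P(0)\big)}{(1-q\kappa_1\overline z)(1-\kappa_2\overline z)},
\end{gather}
where a bar denotes the shift $t\to qt$. The polynomials $P$ and $Q$ are
\begin{center}
\begin{tabular}{llll}
(i) & $q$-$\mathrm{P_{VI}}$: & $P=(y-a_1t)(y-a_2t)$, & $Q=\kappa_1\kappa_2(y-a_3)(y-a_4)$;\\
(ii) & $q$-$\mathrm{P_{V}}$: & $P=(y-a_1t)(y-a_2t)$, & $Q=c(y-a_3)$;\\
(iii) & $q$-$\mathrm{P_{III_1}}$: & $P=y(y-a_2t)$, & $Q=c(y-a_3)$;\\
(iv) & $q$-$\mathrm{P_{III_2}}$: & $P=y^2$, & $Q=c(y-a_3)$;\\
(v-1) & $q$-$\mathrm{P_{III_3}}$, surface $A_7^{(1)\prime}$: & $P=y^2$, & $Q=c$;\\
(v-2) & $q$-$\mathrm{P_{III_3}}$, surface $A_7^{(1)}$: & $P=y^2$, & $Q=cy$.
\end{tabular}
\end{center}
The parameters $a_j,c,\kappa_1,\rho_1$ are nonzero, $\kappa_2\ne0$ in (i) and $\kappa_2=0$ otherwise, and $\rho_2$ is fixed by $\rho_1\rho_2t^2=P(0)Q(0)$. We always assume $a_1\ne a_2$, $a_3\ne a_4$, $\kappa_1\ne\kappa_2$ and $\rho_1\ne\rho_2$, which restricts only (i) and (ii).

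Equations (i)--(iii) are those of \cite{MN}. Equations (iv) and (v-1) take the form used there after a rescaling and the renaming of $(\overline z,y)$ as $(y,z)$. In (v-2) the function $g=1/(q\kappa_1z)$ satisfies the standard form $\overline g\,g^2\underline g=\mathrm{const}\cdot t^{-1}(1-g)$, where $\underline g=g(t/q)$.

In rank one, \eqref{bi} is the pair of equations of the quantum dilogarithm, and $b\leftrightarrow1/b$ is Faddeev's modular duality \cite{F}; see also \cite{Ru}. The closest earlier work is that of Buslaev and Fedotov \cite{BF}. For real steps and unimodular $2\times2$ trigonometric polynomial matrices, they constructed minimal entire solutions and proved that the monodromy matrices are again trigonometric polynomials. The idea of taking the second shift as the monodromy is theirs. Gluing along a line to solve a difference equation follows Krichever \cite{Kr}, and the language of bundles follows Arinkin and Borodin \cite{AB}. A Riemann--Hilbert correspondence for quantum tori including the case $|q|=1$ has been proposed in lectures by Kontsevich \cite{Ko}. What we add is a correspondence in all ranks and for all singularities, its invertibility in families, and the solution of \eqref{qP}.

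Section~\ref{s2} collects the algebraic facts that we need. In Sections~\ref{s3}--\ref{s5} we pass from $q$ to $\tilde q$, first for linear systems, then for connections, and finally for the $q$-Painlev\'e equations.

{\it Notations.} Let $\Re b>0$, and put
\begin{gather*}
q^{1/2}=e^{\pi ib^2},\qquad \xi=e^{2\pi bx},\qquad m=\min\big(\Re b,\Re b^{-1}\big),\qquad \Gamma=ib\Z_{\ge0}+ib^{-1}\Z_{\ge0}.
\end{gather*}
A tilde means that $b$ is replaced by $1/b$. The shift $x\to x+ib$ multiplies $\xi$ by $q$ and fixes $\tilde\xi$. The function $g_{\mu,\alpha}(x)=\exp(-\pi i\mu x^2+2\pi\alpha x)$ satisfies
\begin{gather*}
\frac{g_{\mu,\alpha}(x+ib)}{g_{\mu,\alpha}(x)}=e^{2\pi ib\alpha}\big(q^{1/2}\xi\big)^\mu,\qquad
|g_{\mu,\alpha}(s+ih)|=\mathrm{const}\cdot e^{2\pi(\Re\alpha+\mu h)s}\quad(s,h\in\R),
\end{gather*}
and the same equation with $1/b$. A {\it half-strip of height $H$} is a set $\{\Re x>R,\ |\Im x|\le H\}$. A function is {\it tempered at $+\infty$} if for every $H$ it is holomorphic and $O(e^{C\Re x})$, for some $C$, on some half-strip of height $H$. The definition at $-\infty$ is analogous. Let $\cF$ be the ring of meromorphic functions on $\C$ tempered at both ends. An $ib$-periodic function tempered at $+\infty$ is a function of $\tilde\xi$ meromorphic at $\tilde\xi=\infty$. Hence the $ib$-periodic elements of $\cF$ form $\C(\tilde\xi)$, and the $i/b$-periodic ones form $\C(\xi)$.

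We use the quantum dilogarithm \cite[Appendix]{FKV} in the following normalization, with $\omega=(b+b^{-1})/2$. It is a meromorphic function $\varphi$ with zeros in $2i\omega+\Gamma$ and poles in $-\Gamma$, and $\varphi(x+ib)=(1-\xi)\varphi(x)$. In horizontal strips, $\varphi\to1$ at $-\infty$ and $\varphi\sim\mathrm{const}\cdot e^{-\pi i(x-i\omega)^2}$ at $+\infty$.

\section{Results on linear systems from \cite{Ke} and \cite{JS}}\label{s2}

In this section, we recall the formal theory and the Lax form. Neither depends on $|q|$. The decomposition of a difference module into pure modules, over a complete field with an isometric automorphism, has the following special case.

\begin{Theorem}[{\cite[Section~14.4]{Ke}}]\label{thmK}
Let $p\in\C^\times$ and $A\in\GL_n(\C((\eta)))$. After $\eta$ and $p$ are replaced by their $d$-th roots for a suitable $d$, there is $F\in\GL_n(\C((\eta)))$ such that $F(p\eta)^{-1}A(\eta)F(\eta)$ is block diagonal, with blocks $\eta^kB(\eta)$, where $k\in\Z$ and $B$ is invertible over $\C[[\eta]]$.
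\end{Theorem}

\begin{Proposition}\label{formal}
The blocks can be chosen so that each $B(0)$ has a single eigenvalue.
\end{Proposition}
\begin{proof}
Let $B(0)=\diag(C_1,C_2)$, where $C_1$ has a single eigenvalue $\lambda$ which is not an eigenvalue of $C_2$. The gauge matrix $\diag(\eta,1)$ keeps $B$ invertible over $\C[[\eta]]$ and replaces $\lambda$ by $\lambda/p$. After finitely many such steps, distinct eigenvalues lie in distinct $p^\Z$-orbits. Then $Y\mapsto B(0)Y-p^jYB(0)$ is bijective on the blocks between distinct generalized eigenspaces. So these blocks are removed successively by gauge matrices $1+\eta^jY$.
\end{proof}

A {\it Lax matrix} at time $t$ is a $2\times2$ matrix $A(\xi)=A_0+A_1\xi+A_2\xi^2$ with
\begin{gather*}
A_2=\diag(\kappa_1,\kappa_2),\qquad \tr A_0=(\rho_1+\rho_2)t,\qquad \det A(\xi)=P(\xi)Q(\xi).
\end{gather*}
We call it {\it nonspecial} if the entry $A_{12}$ has degree one and its zero $y$ satisfies $yP(y)Q(y)\ne0$. Its {\it coordinates} are then $y$ and $z=A_{22}(y)/(qQ(y))$. The next two propositions are the Lax form of \cite{JS} and degenerations of it, cf.\ \cite{Mu}. We prove them in order to treat all six cases at once.

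\begin{Proposition}\label{chart}
For $(y,z)\in(\C^\times)^2$ there is a unique Lax matrix $A[y,z]$ with
\begin{gather*}
A_{12}=\xi-y,\qquad A_{11}(y)=P(y)/(qz),\qquad A_{22}(y)=qzQ(y),
\end{gather*}
and it is holomorphic in all arguments. Nonspecial Lax matrices are classified up to constant conjugation by their coordinates, and the only constant matrices commuting with them are scalars.
\end{Proposition}
\begin{proof}
The four lower coefficients of $A_{11}$ and $A_{22}$ are subject to four linear equations: the two values at $y$, the trace of $A_0$, and the coefficient of $\xi^3$ in $\det A$. These have a unique solution, since $y\ne0$ and $\kappa_1\ne\kappa_2$. Then $A_{21}=(A_{11}A_{22}-PQ)/(\xi-y)$ is a polynomial of degree at most one. A constant matrix conjugating one Lax matrix into another commutes with $A_2$, so it is diagonal.
\end{proof}

\begin{Proposition}\label{factor}
Let $y,z,\overline y,\overline z\in\C^\times$ satisfy \eqref{qP}, with nonzero denominators and $\overline P(\overline y)Q(\overline y)\ne0$. Then there are $N=\xi+N_0$ and $M=A_2\xi+M_0$ with $\det N=\overline P$ and $\det M=Q$ such that
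\begin{gather*}
A=q^{-1}N(q\xi)M(\xi),\qquad \overline A=M(\xi)N(\xi)
\end{gather*}
are nonspecial Lax matrices at times $t$, $qt$ with coordinates $(y,z)$, $(\overline y,\overline z)$. In particular, $\overline A(\xi)=R(q\xi)A(\xi)R(\xi)^{-1}$ with $R=\xi N(\xi)^{-1}$.
\end{Proposition}
\begin{proof}
Note that $\overline P(q\xi)=q^2P(\xi)$. Write $N_0=(n_{jk})$ and $M_0=(m_{jk})$, and put $m_{12}=1$, $n_{12}=-q\overline z$. Then $A_{12}$ and $\overline A_{12}$ have degree one, and they vanish at $y$ and $\overline y$ if
\begin{gather}\label{yy}
(1-\kappa_2\overline z)y=\overline zm_{22}-n_{11}/q,\qquad (1-q\kappa_1\overline z)\overline y=q\overline zm_{11}-n_{22}.
\end{gather}
We also impose $n_{11}+n_{22}=qP'(0)$ and $\kappa_1m_{22}+\kappa_2m_{11}=Q'(0)$. As $\kappa_1\ne\kappa_2$, these four equations determine the diagonal entries. Choose $n_{21}$, $m_{21}$ so that $\det N_0=q^2P(0)$ and $\det M_0=Q(0)$. The product of the right-hand sides of \eqref{yy} equals
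\begin{gather*}
q\overline z^2\det M_0-\overline z\tr(N_0M_0)+q^{-1}\det N_0 .
\end{gather*}
So the second equation of \eqref{qP} gives $\tr(N_0M_0)=q(\rho_1+\rho_2)t$, and $A$, $\overline A$ are Lax matrices. Finally, with $e_2=(0,1)^\tp$, the equations \eqref{yy} say that
\begin{gather*}
M(y)e_2=\overline z^{-1}\adj(y+N_0/q)e_2,\qquad N(\overline y)e_2=q\overline z\adj(M(\overline y))e_2 .
\end{gather*}
Hence $A_{22}(y)=P(y)/\overline z=qzQ(y)$ and $\overline A_{22}(\overline y)=q\overline zQ(\overline y)$.
\end{proof}

\section{From $q$-systems to $\tilde q$-systems}\label{s3}

In this section, we construct the correspondence for arbitrary rational systems. The following proposition is the only analytic input. It solves the equation along a line and not in powers of $\xi$, which is why no small divisors occur.

\begin{Proposition}\label{small}
Let $H>\Re b$. Let $V$ be a holomorphic matrix on a half-strip of height $H+1$, with $V=O(e^{-\delta\Re x})$ for some $\delta>0$. Then there is a holomorphic matrix $X$ on a half-strip of height $H$ such that
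\begin{gather*}
X(x+ib)=(1+V(x))X(x),\qquad X\to1\quad\text{uniformly as }\Re x\to+\infty .
\end{gather*}
If $b$ and $V$ depend holomorphically on parameters, with locally uniform bounds, then locally so does $X$.
\end{Proposition}
\begin{proof}
Choose $0<\varepsilon<\min(\delta,2\pi\Re b^{-1})$. The function $e^{-b(p+i\varepsilon)}-1$ has no real zero $p$. It tends to $-1$ as $p\to+\infty$, and is comparable with $e^{-bp}$ as $p\to-\infty$. Its reciprocal is therefore the symbol of a bounded Fourier multiplier $\mathcal C$ on $L^2(\R)$, and remains bounded after multiplication by $e^{-bp}$. Let $V_R$ be equal to $V$ on $[R,\infty)$ and to zero on $(-\infty,R)$. For large $R$, the contraction principle gives a unique $u\in L^2(\R)$ with
\begin{gather*}
u=\mathcal C\big(V_Ru+e^{\varepsilon x}V_R\big).
\end{gather*}
Both $\hat u$ and $e^{-bp}\hat u$ are square integrable. So $u$ is holomorphic in $0<\Im x<\Re b$, with bounded $L^2$ norms on horizontal lines and with $L^2$ boundary values, and
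\begin{gather*}
e^{-i\varepsilon b}u(x+ib)-u(x)=V_R(x)u(x)+e^{\varepsilon x}V_R(x)
\end{gather*}
for almost all real $x$. Thus $X=1+e^{-\varepsilon x}u$ satisfies the required equation for almost all $x>R$. By Morera's theorem, the equation continues $X$ holomorphically to the interior of a half-strip of height $H+1$. It also shows that $e^{\varepsilon x}(X-1)$ is square integrable there. The mean value inequality gives $X=1+O(e^{-\varepsilon\Re x})$ for $|\Im x|\le H$. All estimates are locally uniform in the parameters, and $\mathcal C$ and the fixed point depend holomorphically on them.
\end{proof}

The substitution $x\to-x$ gives the same statement at $-\infty$.

By a {\it $q$-system} we mean a matrix $A\in\GL_n(\C(\xi))$. A morphism $A\to A'$ is a rational matrix $R$ with $R(q\xi)A(\xi)=A'(\xi)R(\xi)$. So isomorphisms are rational gauge transformations.

\begin{Theorem}\label{thmA}
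For every $q$-system $A$ there are $\Psi\in\GL_n(\cF)$ and a $\tilde q$-system $\tilde A$ satisfying \eqref{bi}. The matrix $\Psi$ is unique up to right multiplication by $\GL_n(\C(\tilde\xi))$. The assignment $A\mapsto\tilde A$ is a $\C$-linear anti-equivalence from $q$-systems to $\tilde q$-systems, compatible with tensor products. Its inverse is the same construction for $1/b$.
\end{Theorem}
\begin{proof}
First, we solve the equation near $+\infty$. Apply Proposition~\ref{formal} with $\eta=e^{-2\pi bx/d}$. The blocks have the form $e^{2\pi ib\alpha}(q^{1/2}\xi)^\mu(U+O(\eta))$, with $\mu\in\Z/d$ and $U$ unipotent. Let $D(x)$ be the direct sum of the matrices $g_{\mu,\alpha}(x)U^{x/ib}$. Let $F(x)$ be the formal gauge matrix truncated at a high order in $\eta$, and put
\begin{gather*}
1+V(x)=D(x+ib)^{-1}F(x+ib)^{-1}A(\xi)F(x)D(x).
\end{gather*}
Fix $H>\Re b$. On a half-strip of height $H+1$ the diagonal blocks of $V$ are $O(|x|^{2n}|\eta|)$. The other blocks are $O(|\eta|^re^{C\Re x})$, where $r$ can be made arbitrarily large and $C$ does not depend on $r$. So Proposition~\ref{small} applies, and $\Phi^+=FDX$ is a fundamental solution. The equation continues it to half-strips of any height, and $(\Phi^+)^{\pm1}$ are tempered because $A^{\pm1}$ are. In the same way we obtain $\Phi^-$ at $-\infty$.

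Second, we glue. The zeros and poles of $\det A$ and the poles of $A$ form a discrete set with finitely many points in each horizontal strip. Choose a horizontal line $\ell$ avoiding them. On the closed strip between $\ell$ and $\ell+ib$, take the trivial bundle, and identify the two boundary lines by $A$. This gives a holomorphic bundle on $\C/ib\Z=\{\tilde\xi\in\C^\times\}$, whose sections are the solutions holomorphic on the strip. Extend it to $\PP^1$ by using $\Phi^-$ and $\Phi^+$ as frames at $0$ and $\infty$. A meromorphic frame of this bundle is a fundamental solution $\Psi$, and the equation continues it meromorphically to $\C$. Near the ends, $\Psi=\Phi^\pm C^\pm(\tilde\xi)$ with $C^\pm$ meromorphic at $\tilde\xi=\infty,0$. Hence $\Psi\in\GL_n(\cF)$.

If $\Psi'\in\GL_n(\cF)$ is another solution, then $\Psi^{-1}\Psi'$ is $ib$-periodic, so it is rational in $\tilde\xi$. This proves uniqueness. Taking $\Psi'(x)=\Psi(x+i/b)$ gives $\tilde A$.

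Now let $\Psi$, $\Psi'$ belong to two systems $A$, $A'$. The relation $R\Psi=\Psi'\tilde R^\tp$ is a linear bijection between matrices $R$ and $\tilde R$ over $\cF$. By \eqref{bi}, $R$ is $i/b$-periodic if and only if $\tilde R(x+i/b)\tilde A'=\tilde A\tilde R(x)$. Likewise, $\tilde R$ is $ib$-periodic if and only if $R(x+ib)A=A'R(x)$. So morphisms $A\to A'$ correspond bijectively to morphisms $\tilde A'\to\tilde A$. The equations \eqref{bi} are symmetric under $(b,A,\Psi)\leftrightarrow(1/b,\tilde A,\Psi^\tp)$, which gives the inverse. Finally, $\Psi\otimes\Psi'$ belongs to $A\otimes A'$.
\end{proof}

In particular, for every $q$, two systems are gauge equivalent if and only if their duals are, and every $\tilde q$-system occurs as a dual.

\section{From $q$-connections to $\tilde q$-connections}\label{s4}

In this section, we remove the gauge ambiguity from $\tilde A$. We fix {\it local data} of rank $n$, consisting of
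\begin{itemize}
\item[(D1)] finitely many $x_j\in\C$ and $\nu_j\in\Z^n$, with $x_j-x_k\notin\Gamma$ for $j\ne k$;
\item[(D2)] $\mu^\pm\in\Z^n$ and $\alpha^\pm\in\C^n$ such that, for each sign and some $h^\pm\in\R$, the numbers $\Re\alpha_k^\pm+\mu_k^\pm h^\pm$ $(1\le k\le n)$ lie in an interval of length less than $m$.
\end{itemize}
These conditions are invariant under $b\to1/b$. Condition (D2) is empty at an end where $n=2$ and $\mu_1\ne\mu_2$. Put
\begin{gather*}
\xi_j=e^{2\pi bx_j},\qquad D^\pm=\diag\big(g_{\mu_k^\pm,\alpha_k^\pm}\big),\qquad \Lambda^\pm(\xi)=D^\pm(x+ib)D^\pm(x)^{-1},\\
\Sigma^-=\bigcup_j(x_j-\Gamma),\qquad \Sigma^+=\bigcup_j\big(x_j+ib+ib^{-1}+\Gamma\big),\qquad \Sigma=\Sigma^-\cup\Sigma^+ .
\end{gather*}
The points $\xi_j$ are distinct by (D1). Let $K^+$ and $K^-$ be the groups of holomorphic germs $1+O(\xi^{-1})$ at $\infty$ and $1+O(\xi)$ at $0$.

A {\it $q$-connection} with these data is a vector bundle $E$ on $\PP^1$ with a rational isomorphism $A(\xi)\colon E_\xi\to E_{q\xi}$ such that
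\begin{itemize}
\item[(C1)] $A$ is holomorphic and invertible on $\C^\times$ except at the $\xi_j$, where $A=G_1(\xi-\xi_j)^{\diag\nu_j}G_2$ with $G_1$, $G_2$ holomorphic and invertible;
\item[(C2)] in suitable holomorphic frames, $A\in K^+\Lambda^+K^+$ at $\infty$ and $A\in K^-\Lambda^-K^-$ at $0$.
\end{itemize}
In a {\it holomorphic family}, $b$ and the local data may vary, and all the frames and factors above depend locally holomorphically on the parameters.

We first study the end $+\infty$ and drop the sign; the other end is treated in the same way. Order the indices so that $\mu_1\ge\dots\ge\mu_n$, and form blocks of equal $\mu_k$. The letters $L$, $\Delta$, $U$ denote block lower unipotent, block diagonal and block upper unipotent matrices.

\begin{Proposition}\label{ldu}
Let $B(\xi)$ be meromorphic at $\infty$. Suppose that $B=X_1\Lambda X_2$, where $X_1$, $X_2$ are functions of $x$ tending to $1$ as $x\to+\infty$. Then $B=L\Lambda\Delta U$ with $L,\Delta,U\in K$.
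\end{Proposition}
\begin{proof}
Write $X_1=L_1W$ with $W$ block upper triangular. Then $\Lambda^{-1}W\Lambda\to1$, so we can write $\Lambda^{-1}W\Lambda X_2=L_2\Delta U$ with all factors tending to $1$. Thus $B=L\Lambda\Delta U$ with $L=L_1\Lambda L_2\Lambda^{-1}\to1$. The factors of this decomposition are rational in the entries of $B$ and $\Lambda$. So they are meromorphic at $\infty$ and belong to $K$.
\end{proof}

A fundamental solution $\Phi$ near $+\infty$, written in a holomorphic frame of $E$ at $\infty$, is called {\it adapted} if $\Phi^{\pm1}$ are tempered and
\begin{gather}\label{adapted}
\|\Phi(s+ih)^{\pm1}\|=O\big(\|D(s+ih)^{\pm1}\|\big),\qquad s\to+\infty,
\end{gather}
where $h$ is as in (D2).

\begin{Proposition}\label{end}
For any $r$ there is a holomorphic invertible germ $G$ at $\infty$ such that
\begin{gather}\label{normal}
G(q\xi)^{-1}A(\xi)G(\xi)=L\Lambda\Delta U,\qquad L,U=1+O(\xi^{-r}),\qquad \Delta\in K.
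\end{gather}
For any $H$, if $r$ is large, there is a fundamental solution $\Phi=GDX$ with $X\to1$ on a half-strip of height $H$. If $H>|h|+\Re b+\Re b^{-1}$, the adapted solutions are exactly the products $\Phi C(\tilde\xi)$ with $C$ holomorphic and invertible at $\infty$, and
\begin{gather*}
\Phi(x)^{-1}\Phi(x+i/b)\in\tilde K\tilde\Lambda\tilde K .
\end{gather*}
In a holomorphic family, $\Phi$ can be chosen locally holomorphically.
\end{Proposition}
\begin{proof}
Proposition~\ref{ldu} gives \eqref{normal} for $r=1$. The gauge matrix $L(\xi/q)$ turns $L\Lambda\Delta U$ into $\Lambda\Delta UL(\xi/q)$. Write $UL(\xi/q)=L_1\Delta_1U_1$. Then $L_1-1$ and $U_1-1$ vanish at least to the same orders as $L-1$ and $U-1$. Moving $L_1$ to the left of $\Lambda\Delta$ raises its order by at least one. The gauge matrix $U^{-1}$ improves $U$ in the same way. Iteration gives \eqref{normal}.

Put $1+V=D^{-1}\Lambda^{-1}L\Lambda\Delta UD$. Within a block the Gaussian factors cancel and $|\Re(\alpha_j-\alpha_k)|<\Re b$, so $D^{-1}(\Delta-1)D$ decays exponentially. The other terms of $V$ do so on a given half-strip when $r$ is large. Proposition~\ref{small} gives $X$, and $\Phi$ is adapted.

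If $\Phi'$ is adapted, then $C=\Phi^{-1}\Phi'$ and $C^{-1}$ are meromorphic at $\tilde\xi=\infty$. On the line $\Im x=h$ they are $O(\|D\|\,\|D^{-1}\|)$, which is $o(|\tilde\xi|)$ by (D2). So they have no pole. The converse is clear. Finally, $\Phi(x)^{-1}\Phi(x+i/b)=X(x)^{-1}\tilde\Lambda X(x+i/b)$ is meromorphic at $\tilde\xi=\infty$, and Proposition~\ref{ldu} applies to it. Every step is holomorphic in the parameters, with locally uniform bounds.
\end{proof}

Since $H$ is arbitrary, the class of adapted solutions does not depend on the choice of $h$.

Let $(E,A)$ be a $q$-connection and $(\tilde E,\tilde A)$ a $\tilde q$-connection with the same local data. Pull both bundles back to the $x$-plane. A {\it duality} between them is a meromorphic section $\Psi$ of $E\otimes\tilde E$ such that, in local frames, $\Psi$ satisfies \eqref{bi}, is holomorphic and invertible outside $\Sigma$, and is adapted at both ends.

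\begin{Theorem}\label{thmB}
Every $q$-connection $(E,A)$ admits a duality $\Psi$ with a $\tilde q$-connection $(\tilde E,\tilde A)$ having the same local data. The triple $(\tilde E,\tilde A,\Psi)$ is unique up to a unique isomorphism. The construction takes holomorphic families to holomorphic families and preserves automorphism groups. Its inverse is the same construction for $1/b$. The degrees satisfy
\begin{gather}\label{fuchs}
b\deg E+b^{-1}\deg\tilde E=\sum_k\big(\alpha_k^--\alpha_k^+\big)+\sum_j|\nu_j|(ix_j-\omega),
\end{gather}
where $|\nu_j|$ is the sum of the components of $\nu_j$.
\end{Theorem}
\begin{proof}
First, we construct the bundle. An orbit $x+ib\Z$ meets $\Sigma^-$ in a possibly empty lower segment and $\Sigma^+$ in a possibly empty upper segment. By (D1) there is no point $x\in\Sigma^-$ with $x+ib\in\Sigma^+$. So the points of the orbit outside $\Sigma$ form a nonempty interval. If $A$ is singular at $x$, then $x=x_j+ik/b$; here $x\in\Sigma^-$ for $k\le0$, and $x+ib\in\Sigma^+$ for $k\ge1$. So $A$ is holomorphic and invertible between consecutive points of that interval.

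Let $\cS$ be the sheaf on $\C/ib\Z$ of meromorphic solutions of $\psi(x+ib)=A\psi(x)$ which are holomorphic outside $\Sigma$. By the above, evaluation near any lift $x\notin\Sigma$ identifies $\cS$ locally with $E$. So $\cS$ is a vector bundle. Extend it to $\PP^1$ by using adapted solutions as frames; this is well defined by Proposition~\ref{end}. Put $\tilde E=\cS^*$. In local frames, let $\Psi$ be the matrix whose columns are the frame of $\cS$, and define $\tilde A$ by \eqref{bi}.

Second, we check that $\tilde A$ is a connection. Condition (C2) is the last formula of Proposition~\ref{end}. The matrix $\tilde A$ is holomorphic and invertible at $\tilde\xi$ if some lift $x$ satisfies $x\notin\Sigma^-$ and $x+i/b\notin\Sigma^+$, since then both $x$ and $x+i/b$ lie outside $\Sigma$. If there is no such lift, some lift satisfies $x\in\Sigma^-$ and $x+ib+i/b\in\Sigma^+$. Then $x\in(x_j-\Gamma)\cap(x_k+\Gamma)$, and (D1) forces $x=x_j=x_k$. Near $x=x_j$ we use
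\begin{gather*}
\tilde A(\tilde\xi)^\tp=\Psi(x+ib)^{-1}A(\xi)\Psi(x+i/b).
\end{gather*}
The points $x_j+ib$ and $x_j+i/b$ lie outside $\Sigma$ by (D1). So $\tilde A$ has the same elementary divisors as $A$, which is (C1).

The columns of any duality are frames of $\cS$. This gives uniqueness, and hence the statement on automorphisms. The definition of a duality is symmetric under $(b,E,\Psi)\leftrightarrow(1/b,\tilde E,\Psi^\tp)$, which gives the inverse. In a family, a lift outside $\Sigma$ stays outside $\Sigma$ for nearby parameters, and the frames at the ends vary holomorphically. So $(\tilde E,\tilde A)$ is a holomorphic family.

It remains to prove \eqref{fuchs}. Trivialize $E$ and $\tilde E$ over $\C$. Both $\det\Psi$ and
\begin{gather*}
f(x)=\det D^-(x)\prod_j\varphi(x-x_j)^{|\nu_j|}
\end{gather*}
solve the scalar equation with coefficient $\det A$, and have no zeros or poles outside $\Sigma$. Their ratio is thus a function of $\tilde\xi$ without zeros or poles on $\C^\times$. It has a nonzero limit at $0$ and is meromorphic at $\infty$, so it is constant. At $+\infty$ we have $\det\Psi\sim\mathrm{const}\cdot\xi^{\deg E}\tilde\xi^{\deg\tilde E}\det D^+$. Comparing the terms linear in $x$ in the exponents gives \eqref{fuchs}.
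\end{proof}

Isomonodromic deformations move singular points by $\xi_j\to q\xi_j$. We show that they do not change the dual. Let $J$ be a set of indices. Replace $x_j$ by $x_j+ib$ for $j\in J$, assume that (D1) still holds, and let $\Sigma'$ be the new set.

\begin{Proposition}\label{iso}
Let $\Psi$ be a duality for $(E,A)$, and let $R$ be a rational isomorphism from $E$ to a bundle $E'$. Suppose that $R$ is holomorphic and invertible on $\C^\times$ except at the $q\xi_j$, and that $R(q\xi)A(\xi)$ is holomorphic and invertible at the $\xi_j$, for $j\in J$. Then $R\Psi$ is holomorphic and invertible outside $\Sigma'$.
\end{Proposition}
\begin{proof}
Let $x\notin\Sigma'$. If $x\notin x_j+ib+i\Z/b$ for all $j\in J$, then $x\notin\Sigma$ and $R$ is regular at $x$. Otherwise $x=x_j+ib+ik/b$ with $j\in J$ and $k\ge1$. Then $x-ib\notin\Sigma^-$ by (D1), and $x-ib\notin\Sigma^+$ because $\Sigma^++ib\subset\Sigma'$. So both factors of $R(\xi)\Psi(x)=[R(\xi)A(\xi/q)]\,\Psi(x-ib)$ are regular and invertible at $x$.
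\end{proof}

\begin{Remark}
Suppose also that $R$ is a power of $\xi$ times a holomorphic invertible matrix at each end. Then $R\Psi$ is a duality between the transformed connection and the {\it same} $(\tilde E,\tilde A)$, with $\alpha^\pm$ shifted by the corresponding multiples of $b$. So the dual connection is a complete first integral of these transformations in any rank. In rank two they define the $q$-Garnier system \cite{S2}.
\end{Remark}

\section{From $q$-$\mathrm P$ to $\tilde q$-$\mathrm P$}\label{s5}

In this section, we solve \eqref{qP}. Fix one of the six cases, and let $l$ be the number of nonzero roots of $P$. We attach local data to the equation at $t=1$ by choosing logarithms. The $\xi_j$ are the nonzero roots of $PQ$, with $\nu_j=(1,0)$, and
\begin{gather*}
\Lambda^+=\diag\Big(\kappa_1\xi^2,\ \frac{\text{highest term of }PQ}{\kappa_1\xi^2}\Big),\qquad
\Lambda^-=\diag\Big(\rho_1t,\ \frac{\text{lowest term of }PQ}{\rho_1t}\Big).
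\end{gather*}
The data at time $t=e^{2\pi b\theta}$ are obtained by
\begin{gather*}
x_j\to x_j+\theta\quad(\text{for the roots of }P),\qquad \alpha_1^-\to\alpha_1^--i\theta,\qquad \alpha_2^-\to\alpha_2^--i(l-1)\theta .
\end{gather*}
Let $\cP$ be the complex manifold of all $(b,x_j,\alpha^\pm)$ with the following properties:
\begin{itemize}
\item (D1) holds among the roots of $P$ and among the roots of $Q$;
\item (D2) holds, and $\alpha_1\ne\alpha_2$ at an end with $\mu_1=\mu_2$;
\item the right-hand side of \eqref{fuchs} is zero.
\end{itemize}
These properties do not depend on $\theta$. We call $\theta$ {\it resonant} if (D1) fails for a root of $P$ and a root of $Q$. For each point of $\cP$ the resonant times form a discrete set, which is empty in (iv), (v-1) and (v-2).

Each point of $\cP$ defines an equation \eqref{qP}, and $b\to1/b$ is an involution of $\cP$. So we also get a {\it dual equation} of the same type, with $\tilde q$ and $\tilde t=e^{2\pi\theta/b}$. Let $T_\theta\colon(y,z)\mapsto(\overline y,\overline z)$ and $\tilde T_\theta$ be their birational time steps. Note that $\theta\to\theta+ib$ multiplies $t$ by $q$ and fixes $\tilde t$.

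\begin{Proposition}
Every equation \eqref{qP}, with any $q\in\C^\times$, comes from a point of $\cP$. For nonresonant $\theta$, the $q$-connections on the trivial bundle with the above data are the constant conjugates of Lax matrices.
\end{Proposition}
\begin{proof}
As $b^2$ is determined modulo $\Z$, we can take $|b|>1$, so that $m=\Re b^{-1}<\Re b$. The $x_j$ are determined modulo $i/b$, and the $\alpha_k^\pm$ modulo $1/b$. Choose them with $|\Re(\alpha_1-\alpha_2)|\le m/2$ at an end with $\mu_1=\mu_2$, and with $|\Im(x_1-x_2)|\le m$ and $|\Im(x_3-x_4)|\le m$ when these roots occur. The only points of $\pm\Gamma$ in this strip are $0,\pm i/b$, which are excluded by $a_1\ne a_2$ and $a_3\ne a_4$. Comparing the highest and lowest terms of $PQ$ shows that the right-hand side of \eqref{fuchs} lies in $\Z/b$. In (ii)--(v-2) we make it zero by changing $\alpha_2^+$. In (i) there are two admissible choices of $x_1$ differing by $i/b$. We use them to fix the parity, and then shift both $\alpha_k^+$ together.

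For a Lax matrix, $A_2$ and $A_0$ have distinct eigenvalues. Diagonalizing them and taking the triangular decomposition of $A$ gives (C2). The zeros of $\det A$ in $\C^\times$ are simple, which gives (C1). Conversely, (C1) and (C2) make $A$ a quadratic polynomial with the required determinant and the required eigenvalues of $A_2$ and $A_0$.
\end{proof}

By \eqref{fuchs}, the dual of a Lax matrix has degree zero. If its bundle is trivial, it is a Lax matrix of the dual equation.

\begin{Proposition}\label{inv}
Let $\theta$ and $\theta+ib$ be nonresonant. Then the matrices $A$ at $\theta$ and $\overline A$ at $\theta+ib$ in Proposition~\ref{factor} have the same dual connection.
\end{Proposition}
\begin{proof}
Let $\Psi$ be a duality for $A$, and let $R=\xi N^{-1}$. Then $R\Psi$ satisfies \eqref{bi} with $\overline A$ and the same $\tilde A$. Since $R(q\xi)A(\xi)=\xi M(\xi)$, Proposition~\ref{iso} applies, with $J$ the set of nonzero roots of $P$. At $\infty$ we have $R=1+O(\xi^{-1})$, so $R\Psi$ is adapted there.

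At $0$ write $\Psi=GD^-XC(\tilde\xi)$ as in Proposition~\ref{end}, with $r$ and $H$ large. We claim that
\begin{gather*}
G'=N^{-1}G\diag\big(1,\xi^{2-l}\big)
\end{gather*}
is holomorphic and invertible at $0$. Since $\det N$ vanishes to order $2-l$, this is clear for $l=2$. For $l<2$, the determinant of $G'$ is a unit and its second column is holomorphic. By \eqref{normal}, the first column $f$ of $G$ satisfies $A(\xi)f(\xi)=\lambda(\xi)f(q\xi)+O(\xi^r)$ with $\lambda(0)=\rho_1t\ne0$. Hence
\begin{gather*}
N(q\xi)^{-1}f(q\xi)=\frac{M(\xi)f(\xi)}{q\lambda(\xi)}+O\big(\xi^{r-2}\big)
\end{gather*}
is holomorphic, and the claim follows. Therefore $R\Psi=G'\diag(\xi,\xi^{l-1})D^-XC$. The matrix $\diag(\xi,\xi^{l-1})D^-$ is $D^-$ at time $\theta+ib$. So $R\Psi$ is adapted at $-\infty$ as well.
\end{proof}

\begin{Proposition}\label{generic}
Let $\theta$ be nonresonant. For almost all $(y,z)$, the dual of $A[y,z]$ is a nonspecial Lax matrix.
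\end{Proposition}
\begin{proof}
Call a connection simple if its automorphisms are scalars. We show that the simple connections of degree zero, other than nonspecial Lax matrices, lie in countably many holomorphic families of dimension at most one. This suffices when applied to $1/b$. Indeed, the dual of a nonspecial $A[y,z]$ is simple. If it lies in one of these families, then by Theorem~\ref{thmB} the point $(y,z)$ lies in the image of an open subset of the base under a holomorphic map. Such an image has measure zero.

Let $E=\mathcal O(k)\oplus\mathcal O(-k)$ with $k\ge0$. The entries of $A$ are polynomials, with
\begin{gather*}
\deg A_{11},\ \deg A_{22}\le2,\qquad \deg A_{12}\le2+2k,\qquad \deg A_{21}\le2-2k .
\end{gather*}

Suppose first that $A_{21}=0$; this covers $k\ge2$ and all triangular matrices with $k=0$. Then $A_{11}A_{22}=PQ$, and the eigenvalue $\kappa_1\ne0$ at $\infty$ leaves finitely many choices for $A_{11}$ and $A_{22}$. A unipotent automorphism of $E$ adds $u(q\xi)A_{22}-A_{11}u(\xi)$ to $A_{12}$, where $\deg u\le2k$. This linear map of $u$ is injective because the connection is simple, so its cokernel has dimension two. Modulo diagonal automorphisms, one parameter remains.

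Suppose next that $k=1$ and $A_{21}\ne0$. We can make $A_{21}=1$ and $A_{22}=0$. Then $A_{12}=-PQ$, and the traces at $0$ and $\infty$ fix two of the three coefficients of $A_{11}$.

Suppose finally that $A$ is a special Lax matrix which is not triangular. Its diagonal is determined by $A_{11}(0)$ and $A_{11}'(0)$. Given these, the nonzero polynomial $A_{12}A_{21}=A_{11}A_{22}-PQ$ leaves finitely many choices up to diagonal conjugation. As $A$ is special, this polynomial has zero coefficient of $\xi^2$, or vanishes at $0$ or at some $\xi_j$. Each of these is a nonconstant polynomial condition on $A_{11}(0)$, since $\kappa_1\ne\kappa_2$. Again one parameter remains.
\end{proof}

\begin{Proposition}\label{mero}
Let $S_0$ be a connected submanifold of $\cP\times\C$ not contained in the resonant locus. Every point of $S_0\times(\C^\times)^2$, resonant or not, has a neighborhood $W$ with a proper analytic subset $Z$ such that, on $W\setminus Z$, the time is nonresonant and both $A[y,z]$ and its dual are nonspecial Lax matrices. The coordinates of the dual extend meromorphically to $W$.
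\end{Proposition}
\begin{proof}
Write $A_s$ for the Lax matrix at $s\in W$. Take $W$ to be a ball so small that $\det A_s$ has no zero on a fixed horizontal line $\ell$ for $s$ in its closure. Glue along $\ell$ as in Theorem~\ref{thmA}, and use adapted solutions as frames at the ends; their construction does not use (D1). This gives a holomorphic family of bundles $\cS_s'$ over $W$.

Only finitely many of the points $u_k(s)\in\Sigma$, each of the form $x_j+ibn_1+in_2/b$, meet the closed strip between $\ell$ and $\ell+ib$ for some $s\in W$. For nonresonant $s$, the bundle $\cS_s$ of Theorem~\ref{thmB} differs from $\cS_s'$ only at their images $[u_k]$. Choose translates $v_k\in u_k+ib\Z$ which lie outside $\Sigma$ for one nonresonant $s$. They then do so for all $s$ outside a proper analytic subset. For such $s$ and a large fixed $r$, $H^0(\cS_s)$ consists of those sections of $\cS_s'(r\sum_k[u_k])$ which, as solutions, have no pole at the $v_k$.

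For large $r$, the group $H^1$ of the twisted bundle vanishes on $W$. So its sections have a basis holomorphic in $s$, consisting of solutions meromorphic on $W\times\C$. The coefficients of their principal parts at $v_k$ are meromorphic in $s$. Hence, off a proper analytic subset, $H^0(\cS_s)$ is the kernel of a matrix of meromorphic functions, and it has a basis meromorphic in $s$.

By Proposition~\ref{generic}, $\cS_s$ is trivial for almost all $s$. So this basis forms a $2\times2$ matrix $\Psi_s$ whose determinant is not identically zero. As $\deg\cS_s=0$, it is a frame of $\cS_s$ off a proper analytic subset. Thus $\tilde A_s=(\Psi_s(x)^{-1}\Psi_s(x+i/b))^\tp$ is a quadratic polynomial in $\tilde\xi$ with coefficients meromorphic in $s$. Its leading coefficient has the distinct eigenvalues $\tilde\kappa_1$, $\tilde\kappa_2$, so it can be diagonalized meromorphically. The resulting Lax matrix is nonspecial for almost all $s$, hence off a proper analytic subset, and its coordinates are meromorphic.
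\end{proof}

We denote the coordinates of the dual of $A[y,z]$ by $\cR_b(\theta)(y,z)$, and omit the other parameters.

\begin{Theorem}\label{thmC}
In each of the cases {\rm(i)--(v-2)}, $\cR_b(\theta)(y,z)$ is meromorphic on $\cP\times\C\times(\C^\times)^2$. For every point of $\cP$, and so for every $q\in\C^\times$, it has the following properties.
\begin{enumerate}
\item[\rm(1)] For nonresonant $\theta$, $\cR_b(\theta)$ is a biholomorphism between open dense subsets of $(\C^\times)^2$, with inverse $\cR_{1/b}(\theta)$.
\item[\rm(2)] We have
\begin{gather}\label{ren}
\cR_b(\theta+ib)\circ T_\theta=\cR_b(\theta),\qquad \cR_b(\theta+i/b)=\tilde T_\theta\circ\cR_b(\theta).
\end{gather}
\item[\rm(3)] Let $\theta_0$ be nonresonant, let $(y_0,z_0)$ lie in a suitable open dense set, and put $\gamma=\cR_b(\theta_0)(y_0,z_0)$. Then
\begin{gather*}
(y,z)=\cR_{1/b}(\theta)(\gamma),\qquad t=e^{2\pi b\theta},
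\end{gather*}
is a solution of \eqref{qP}, meromorphic in $\theta\in\C$, with the value $(y_0,z_0)$ at $\theta_0$.
\item[\rm(4)] For every $\theta_0\in\C$ and every $(y_0,z_0)\in(\C^\times)^2$, there is a solution of \eqref{qP}, meromorphic in $\theta\in\C$, with the value $(y_0,z_0)$ at $\theta_0$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Meromorphy is Proposition~\ref{mero}. The set where the time is nonresonant and both Lax matrices are nonspecial is open, and $\cR_b$ is holomorphic there by Theorem~\ref{thmB}. The same theorem and Propositions~\ref{chart} and~\ref{generic} give (1). The first identity in \eqref{ren} is Proposition~\ref{inv}. The second follows from the first for $1/b$, together with (1).

For (3), take the initial value in the domain of (1) and such that Proposition~\ref{factor} applies. The function $F(\theta)=\cR_{1/b}(\theta)(\gamma)$ is holomorphic at $\theta_0$, so it is a well defined meromorphic function on $\C$. The dual Lax matrix with coordinates $\gamma$ is $ib$-periodic in $\theta$. By Proposition~\ref{inv} and Theorem~\ref{thmB}, $F(\theta+ib)=T_\theta F(\theta)$ for $\theta\ne\theta_0$ near $\theta_0$. So this holds identically.

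For (4), we allow $\gamma$ to be an $ib$-periodic function of $\theta$. Put $\varepsilon=\theta-\theta_0$ and $f(\theta,v)=\cR_b(\theta)(v)$. Take $Z$ from Proposition~\ref{mero}, with $S_0$ the $\theta$-line. Enlarge it so that, off $Z$, Proposition~\ref{factor} applies and $\theta+ib$ is nonresonant. Choose a holomorphic germ $v(\theta)$ with $v(\theta_0)=(y_0,z_0)$ whose graph is not contained in $Z$. Then $\gamma(\theta)=f(\theta,v(\theta))$ and the Jacobian matrix $J(\theta)=\partial_vf(\theta,v(\theta))$ are meromorphic germs, and $J$ is invertible by (1). Writing $f$ as a quotient of holomorphic functions, we find an integer $k$ such that $J^{-1}=O(\varepsilon^{-k})$ and, for all large $r$,
\begin{gather*}
f(\theta,v+\varepsilon^rw)=\gamma+\varepsilon^rJw+\varepsilon^{2r-k}h(\varepsilon,w)
\end{gather*}
with $h$ holomorphic near $(0,0)$. Fix a large $r>2k$. The function $\tilde t-\tilde t_0$ is a local coordinate at $\theta_0$. So there is $\gamma'=\gamma+O(\varepsilon^{2r})$ whose two components have the form $(\tilde t-\tilde t_0)^{n}\exp p(\tilde t)$, with $n\in\Z$ and $p$ a polynomial. The equation $f(\theta,v+\varepsilon^rw)=\gamma'$ reads
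\begin{gather*}
w+\varepsilon^{r-k}J^{-1}h(\varepsilon,w)=\varepsilon^{-r}J^{-1}(\gamma'-\gamma).
\end{gather*}
By the implicit function theorem it has a holomorphic solution $w(\varepsilon)$ with $w(0)=0$. Since $r$ is large, the graph of $v'=v+\varepsilon^rw$ is not contained in $Z$.

The function $\gamma'$ is $ib$-periodic, and takes values in $(\C^\times)^2$ outside $\theta_0+ib\Z$. So $F(\theta)=\cR_{1/b}(\theta)(\gamma'(\theta))$ is meromorphic on $\C\setminus(\theta_0+ib\Z)$. It equals $v'$ near $\theta_0$, and satisfies $F(\theta+ib)=T_\theta F(\theta)$ as in (3). Since $T_\theta$ is birational and $F$ is holomorphic at $\theta_0$, it is meromorphic at all points of $\theta_0+ib\Z$.
\end{proof}

\begin{Remark}
Iterating \eqref{ren} gives an exact renormalization formula for long orbits. For integers $k$ and $n$, with the appropriate times in each step,
\begin{gather*}
T^k=\cR_b(\theta')^{-1}\circ\tilde T^{-n}\circ\cR_b(\theta),\qquad \theta'=\theta+ibk-in/b .
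\end{gather*}
If $|q|=1$, then $b$ is real, and the choice $n=\lfloor kb^2\rfloor$ keeps $\theta'$ in a bounded set. So $k$ steps of the $q$-Painlev\'e equation are expressed by about $kb^2$ backward steps of the $\tilde q$-Painlev\'e equation. When $1/b^2$ is an integer, the dual equation is autonomous.
\end{Remark}

\end{document}
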